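\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hw}{\widehat{w}}
\newcommand{\hl}{\widehat{\lambda}}
\newcommand{\ho}{\widehat{\omega}}
\newcommand{\bt}{\boldsymbol{\theta}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\ve}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}
\newtheorem*{thjar}{Jarn\'{\i}k's Identity (1938)}
\newtheorem*{thger}{German's Theorem (2012)}
\newtheorem*{throy}{Roy's Theorem (2015)}
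\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\begin{document}

\title[Uniform exponents on the Veronese curve]{Uniform exponents on the Veronese curve:\\ the joint spectrum near the Dirichlet point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A point of $\R^n$ has $n$ uniform exponents of Diophantine approximation, ranging from simultaneous approximation to approximation by a linear form. We consider their values at the points $(\xi,\xi^2,\dots,\xi^n)$ with $\xi$ transcendental. For every $n\ge2$ we determine the joint spectrum of these exponents in a neighbourhood of the values given by Dirichlet's theorem, and show that it is the same as for unrestricted points of $\R^n$. Each point of this part of the spectrum is attained on a set of positive Hausdorff dimension. As consequences, German's transference inequalities are sharp on the Veronese curve, the spectra of $\hw_n$ and $\hl_n$ contain intervals in every degree $n\ge 2$, and for $n\ge3$ the powers of a real number satisfy no analogue of Jarn\'{\i}k's identity.
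\end{abstract}

\maketitle

\noindent\textit{Mathematics Subject Classification: 11J13; 11J82, 11J83, 11H06, 28A78}

\section{Introduction}

\subsection{Background: the classical pair of exponents}
Fix $n\ge2$. A point $\bt\in\R^n$ is \emph{totally irrational} if $1,\theta_1,\dots,\theta_n$ are linearly independent over $\Q$. For such a point, let $\hw(\bt)$ be the supremum of the $w$ for which
$$|x_0+x_1\theta_1+\dots+x_n\theta_n|\le X^{-w},\qquad 0<\max_i|x_i|\le X$$
is soluble in integers for \emph{all} large $X$. Let $\hl(\bt)$ be the supremum of the $\lambda$ for which the same is true of
$$\max_{1\le i\le n}|x_0\theta_i-x_i|\le X^{-\lambda},\qquad 0<x_0\le X .$$
Dirichlet's theorem gives $\hw\ge n$ and $\hl\ge1/n$, and equality holds almost everywhere. In the plane, either exponent determines the other \cite{Jar}.

\begin{thjar}
If $n=2$, then $1/\hw+\hl=1$.
\end{thjar}

In higher dimensions the identity is replaced by two inequalities \cite{Ger}.

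\begin{thger}
For every totally irrational point of $\R^n$, the pair $(w,\lambda)=(\hw,\hl)$ satisfies
\begin{equation}\label{german}
\frac{n-1}{w}+\lambda\ \le\ 1\ \le\ \frac1w+(n-1)\lambda .
\end{equation}
\end{thger}

Marnat \cite{Mar} and Schmidt \& Summerer \cite{SS16} showed that these inequalities are best possible. Their examples come from the parametric geometry of numbers \cite{SS09,Roy15}, in which all $n$ coordinates of $\bt$ are chosen freely.

The case that matters for approximation by algebraic numbers is that of the \emph{Veronese curve}, where $\bt=(\xi,\xi^2,\dots,\xi^n)$ and only one coordinate is free. The two exponents are then written $\hw_n(\xi)$ and $\hl_n(\xi)$. The \emph{spectrum} of an exponent is the set of its values at transcendental real numbers. The determination of these spectra is a problem going back to Bugeaud \& Laurent \cite{BL}; see \cite[Problem 2.12]{Bug16}.

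The curve certainly imposes constraints of its own. While $\hw$ can be infinite in $\R^n$, Davenport \& Schmidt \cite{DS} proved that $\hw_n(\xi)\le 2n-1$. Sharper upper bounds for $\hw_n$ and $\hl_n$ are due to Po\"els \cite{Poe} and Po\"els \& Roy \cite{PR}. For $n=2$, Roy \cite{Roy04,Roy07} showed that the spectrum of $\hw_2$ has largest element $(3+\sqrt5)/2$ and is dense in $[2,(3+\sqrt5)/2]$. His constructions rest on identities between $2\times2$ matrices. For $n\ge3$, the papers \cite{Poe,PR} record as open even the question of whether either spectrum has more than one point.

\subsection{The general setup and two problems}\label{setup}
The exponents $\hl$ and $\hw$ are the first and last members of a family $\ho_0,\dots,\ho_{n-1}$, originating in the work of Schmidt \cite{Sch} and Laurent \cite{Lau}. The exponent $\ho_j$ measures uniform approximation to $\bt$ by rational affine subspaces of dimension $j$. We describe the family through successive minima.

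For $q\ge0$, let $L_1(\bt,q)\le\dots\le L_{n+1}(\bt,q)$ be the logarithms of the successive minima of $\Z^{n+1}$ with respect to the norm
\begin{equation}\label{norm}
\max\big\{\|\mathbf x\|,\ e^q\,|x_0+x_1\theta_1+\dots+x_n\theta_n|\big\},
\end{equation}
where $\|\cdot\|$ is Euclidean. By Minkowski's second theorem,
\begin{equation}\label{sum}
L_1(\bt,q)+\dots+L_{n+1}(\bt,q)=q+O(1).
\end{equation}
For $1\le k\le n$ put
$$S_k(\bt,q):=L_1(\bt,q)+\dots+L_k(\bt,q),\qquad \varphi_k(\bt):=\limsup_{q\to\infty}\frac{S_k(\bt,q)}{q}.$$
Then, for totally irrational $\bt$,
\begin{equation}\label{dict}
\varphi_k(\bt)=\frac1{1+\ho_{n-k}(\bt)},\qquad \ho_{n-1}=\hw,\qquad \ho_0=\hl ;
\end{equation}
see \cite{Roy16}. For $k=1$ this restates the definition of $\hw$, and for $k=n$ it follows from Mahler's duality. For the remaining $k$ the reader may take it as the definition. On the Veronese curve we write $S_k(\xi,q)$, $\varphi_k(\xi)$, $\ho_j(\xi)$ and so on.

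Almost every point has $\varphi_k=k/(n+1)$ for all $k$. We call the corresponding tuple of exponents the \emph{Dirichlet point}. The joint form of the spectrum problem reads as follows.

\begin{problem}\label{p1}
Which of the tuples $(\ho_0,\dots,\ho_{n-1})$ that occur in $\R^n$ also occur on the Veronese curve? In particular, is \eqref{german} sharp on the curve, or do the powers of a real number obey an identity of Jarn\'{\i}k's type?
\end{problem}

Bugeaud, Cheung \& Chevallier \cite{BCC} ask for the Hausdorff dimension of the set of singular points of the curve. There is a corresponding question for prescribed exponents.

\begin{problem}\label{p2}
When a tuple does occur on the curve, does it occur on a set of positive Hausdorff dimension?
\end{problem}

We solve both problems in a neighbourhood of the Dirichlet point, in every dimension.

\section{Statements of the main theorems}

By a \emph{shape} we mean a point of the simplex
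$$\Delta:=\{\bz\in\R^n:\ 0\le z_1\le\dots\le z_n,\ \ z_1+\dots+z_n=1\}.$$
For a shape $\bz$ and $1\le k\le n$, put
$$f_k(\bz):=\frac{z_1+\dots+z_k}{1+z_k}.$$
This is the share of the total carried by the $k$ smallest of the $n+1$ numbers $z_1,\dots,z_k,z_k,\dots,z_n$. Hence
\begin{equation}\label{fmax}
f_k(\bz)\le\frac k{n+1},\quad\text{with equality only for }\bz=(\tfrac1n,\dots,\tfrac1n).
\end{equation}

\begin{theorem}\label{T1}
Let $n\ge2$. There are constants $c,s>0$, depending only on $n$, such that for all $\omega_0,\dots,\omega_{n-1}\in[0,\infty]$ with $\omega_{n-1}\le n+c$ the following are equivalent.
\begin{enumerate}
\item[(i)] Some totally irrational $\bt\in\R^n$ has $\ho_j(\bt)=\omega_j$ for all $j$.
\item[(ii)] There is a non-empty finite set $\cZ\subset\Delta$ such that
$$\frac1{1+\omega_{n-k}}=\max_{\bz\in\cZ}f_k(\bz)\qquad(1\le k\le n).$$
\item[(iii)] The set of transcendental real $\xi$ with $\ho_j(\xi,\xi^2,\dots,\xi^n)=\omega_j$ for all $j$ has Hausdorff dimension at least $s$.
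\end{enumerate}
\end{theorem}

Most of the work lies in the passage from (ii) to (iii), which comes from the next statement. Let $\Delta(\delta)$ be the set of shapes with $|z_j-1/n|\le\delta$ for all $j$.

\begin{theorem}\label{T2}
Let $n\ge2$. There are constants $\delta,s>0$, depending only on $n$, with the following property. For every non-empty finite set $\cZ\subset\Delta(\delta)$ there is a compact set $\bK\subset[-1,1]$ with $\dim\bK\ge s$ such that
$$\varphi_k(\xi)=\max_{\bz\in\cZ}f_k(\bz)\qquad(\xi\in\bK,\ 1\le k\le n).$$
\end{theorem}

\section{Remarks and corollaries to Theorem \ref{T1}}

Some restriction on $\omega_{n-1}$ is unavoidable: by the bound of Davenport \& Schmidt, (i) does not imply (iii) when $\omega_{n-1}>2n-1$. The constants $c$ and $s$ given by the proof are effective but small. We do not determine the spectrum beyond $n+c$, nor the exact dimension of the sets in (iii).

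For the classical pair the answer to Problem \ref{p1} takes a simple form.

\begin{corollary}\label{C1}
Let $n\le w\le n+c$. There is a transcendental real $\xi$ with
$$\hw_n(\xi)=w\qquad\text{and}\qquad\hl_n(\xi)=\lambda$$
if and only if $(w,\lambda)$ satisfies \eqref{german}. In that case such $\xi$ form a set of Hausdorff dimension at least $s$.
\end{corollary}

\begin{proof}
Necessity is German's Theorem. Conversely, put $z_1=1/w$ and $z_n=\lambda$. If $n\ge3$, let each of $z_2,\dots,z_{n-1}$ equal $(1-z_1-z_n)/(n-2)$. Then \eqref{german} and $w\ge n$ show that $\bz$ is a shape. Since $f_1(\bz)=1/(1+w)$ and $f_n(\bz)=1/(1+\lambda)$, we may apply Theorem \ref{T1} with $\cZ=\{\bz\}$.
\end{proof}

Taking $\lambda=1-(n-1)/w$ gives the lower end of the individual spectra.

\begin{corollary}\label{C2}
For every $n\ge2$, the spectrum of $\hw_n$ contains $[n,n+c]$ and the spectrum of $\hl_n$ contains $\big[\frac1n,\frac{1+c}{n+c}\big]$.
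\end{corollary}

Marnat \cite{Mar} proved that the $n$ uniform exponents are algebraically independent on $\R^n$ when $n\ge3$. They remain so on the curve.

\begin{corollary}\label{C3}
Let $n\ge3$. The set of tuples $(\ho_0(\xi),\dots,\ho_{n-1}(\xi))$ with $\xi$ transcendental contains a non-empty open subset of $\R^n$.
\end{corollary}

\begin{proof}
On the interior of $\Delta$ use the coordinates $y_k=z_1+\dots+z_k$ with $1\le k\le n-1$, and put $y_0=0$, $y_n=1$. Then $f_k=y_k/(1+y_k-y_{k-1})$ has positive partial derivatives in $y_{k-1}$ and $y_k$ and involves no other coordinate. Deleting any one row of the Jacobian of $(f_1,\dots,f_n)$ therefore leaves two triangular blocks with non-zero diagonals. Thus $(f_k)_{k\in J}$ is an open map for every non-empty proper subset $J$ of $\{1,\dots,n\}$.

As $n\ge3$, this applies to $J=\{1,n\}$. So the interior of $\Delta(\delta)$ contains shapes $\bz,\bz'$ with $f_1(\bz)>f_1(\bz')$ and $f_n(\bz)<f_n(\bz')$. After a small perturbation, $f_k(\bz)\ne f_k(\bz')$ for every $k$. Near this pair, $\max\{f_k(\bz),f_k(\bz')\}$ equals $f_k(\bz)$ for $k$ in a fixed non-empty proper subset, and $f_k(\bz')$ for the other $k$. The $n$ maxima thus cover an open set, and Theorem \ref{T2} and \eqref{dict} finish the proof.
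\end{proof}

\subsection*{A remark on the method}
The numbers $\xi$ are limits of roots $\alpha$ of integer polynomials $P$ of degree $n$. This follows the nested construction of singular vectors due to Khintchine; see \cite{KMW} for a general form, which applies to manifolds of dimension at least two. On a curve there is no parameter left once $P(\alpha)=0$ has been imposed, and we need two devices to compensate.

The first is to keep $|P'(\alpha)|$ small. This guarantees that, at a suitable distance from $\alpha$, a second polynomial becomes a good approximation before $P$ ceases to be one (Lemma \ref{exit}). Polynomials with small derivative at a root were used by Bugeaud \cite{Bug03} to separate the exponents of Mahler and Koksma. The second device is that, as $x$ moves at this distance from $\alpha$, the values of all integer polynomials modulo $P(x)$ trace out a dense line in an $n$-dimensional torus. For a limited range of heights we thereby recover $n$ free parameters. We use them to prescribe all the successive minima and to produce the next polynomial with small derivative.

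\section{Three facts from the geometry of numbers}

Constants implied by $\ll$, $\asymp$ and $O(\cdot)$ depend only on $n$ unless a point $\bt$ has been fixed.

Let $\lambda_1\le\dots\le\lambda_d$ be the successive minima of a lattice in a normed space of dimension $d\le n+1$. Their product is comparable to the covolume of the lattice divided by the volume of the unit ball. The lattice has a basis $G_1,\dots,G_d$, ordered by length, such that
\begin{equation}\label{red}
|G_i|\asymp\lambda_i\qquad\text{and}\qquad\Big|\sum a_iG_i\Big|\asymp\max_i|a_i|\,|G_i|\quad(a_i\in\R).
\end{equation}
We call such a basis \emph{reduced}. For this, and for Mahler's theorem on polar bodies, see \cite[Chapter VIII]{Cas}.

The second fact is a standard quantitative form of Kronecker's theorem.

\begin{lemma}\label{kron}
There is a constant $c_0=c_0(n)$ with the following property. Let $\bv\in\R^n$ and $T,\eta>0$ satisfy
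$$T\,|\ba\cdot\bv|+\eta\sum|a_i|\ \ge\ c_0\qquad\text{for all }\ba\in\Z^n\setminus\{0\}.$$
Then, for every $\mathbf y\in\R^n$, each closed interval of length $2T$ contains a $t$ such that all coordinates of $t\bv-\mathbf y$ are within $\eta$ of an integer.
\end{lemma}

\begin{proof}
The left side of the hypothesis is the support function of the convex body $D=[-T,T]\,\bv+[-\eta,\eta]^n$. So the first minimum of the polar body is at least $c_0$. By Mahler's theorem the last minimum of $D$ is at most $1/n$ if $c_0$ is large. Hence $D+\Z^n=\R^n$.
\end{proof}

The third fact is a weak form of a theorem of Elizalde \& Woods \cite{EW}. We include a proof.

\begin{lemma}\label{prim}
Let $\gamma>0$ and let $B$ be sufficiently large. Every real $(n-1)\times n$ matrix with entries in $[-B,B]$ is within $B^\gamma$, entry by entry, of an integer matrix that maps $\Z^n$ onto $\Z^{n-1}$.
\end{lemma}

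\begin{proof}
We may assume $\gamma\le1$. Let $D\le B^{O(1)}$ be a positive integer, and discard at most one residue class modulo each of its $\nu$ prime factors. By inclusion--exclusion, at least $\frac13B^\gamma2^{-\nu}-O(2^\nu)$ integers in $[0,B^\gamma/3]$ survive. Since $2^\nu=B^{o(1)}$, at least two survive.

We must make the exterior product of the rows non-zero modulo every prime. Suppose that $j\le n-2$ rows have been chosen and that their exterior product $\bw$ has this property, with $\bw=1$ if $j=0$. Number the standard basis so that $\bw\wedge\be_1\wedge\be_n\ne0$, and let $D$ be the greatest common divisor of the coordinates of $\bw\wedge\be_1$.

Start from an integer vector $\br$ nearest to the next row. For $i=1,\dots,n$ in turn, replace $\br$ by $\br+m\be_i$ with $0\le m\le B^\gamma/3$. A prime which does not divide both $\bw\wedge\br$ and $\bw\wedge\be_i$ divides $\bw\wedge(\br+m\be_i)$ for at most one class of $m$. We avoid these classes for the primes dividing $D$. No prime divides all the $\bw\wedge\be_i$, so at the end no prime divides both $\bw\wedge\br$ and $\bw\wedge\be_1$. There are two choices of $m$ when $i=n$, so we can also ensure that $\bw\wedge\be_1\wedge\br\ne0$.

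Now a prime dividing $\bw\wedge(\br+m\be_1)$ must divide the fixed non-zero vector $\bw\wedge\be_1\wedge\br$, and it excludes at most one class of $m$. Sieving once more gives the required row $\br+m\be_1$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

In this section we assume Theorem \ref{T2}. We use the following result of \cite{Roy15}, in the formulation of \cite{Roy16}.

\begin{throy}
Let $\bt\in\R^n$. On some half-line $[q_0,\infty)$ there are continuous piecewise linear functions $M_1,\dots,M_{n+1}$, with a discrete set of break points, such that each $M_i(q)-L_i(\bt,q)$ is bounded and the following hold.
\begin{enumerate}
\item[(R1)] $0\le M_1(q)\le\dots\le M_{n+1}(q)$ and $M_1(q)+\dots+M_{n+1}(q)=q$.
\item[(R2)] Between consecutive break points one function has slope $1$ and the others are constant.
\item[(R3)] If $M_r$ has slope $1$ just before $q$, if $M_{r'}$ has slope $1$ just after $q$, and if $r<r'$, then $M_r(q)=\dots=M_{r'}(q)$.
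\end{enumerate}
\end{throy}

\begin{proposition}\label{decomp}
Let $\bt\in\R^n$ be totally irrational and let $1\le k\le n$. There is a shape $\bz$ with
$$f_k(\bz)=\varphi_k(\bt)\qquad\text{and}\qquad f_j(\bz)\le\varphi_j(\bt)\quad(1\le j\le n).$$
\end{proposition}

\begin{proof}
Put $\Sigma_j=M_1+\dots+M_j$, so that $\varphi_j(\bt)=\limsup\Sigma_j(q)/q$. Away from the break points, let $r(q)$ be the index of the function with slope $1$ and let $h(q)$ be its value. By (R1) and (R3), $h$ can only jump downwards. Therefore
\begin{equation}\label{speed}
h(q''+)-h(q'-)\le q''-q'\qquad(q'\le q'').
\end{equation}

Total irrationality gives $M_1(q)\to\infty$, so every index is taken by $r(q)$ for arbitrarily large $q$. The ratio $\Sigma_k(q)/q$ is non-decreasing while $r\le k$ and non-increasing otherwise. Its upper limit is thus approached along points $q$ with $r(q-)\le k<r(q+)$. At such a point, (R3) gives
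$$h(q-)=h(q+)=M_k(q)=M_{k+1}(q).$$
Delete $M_{k+1}(q)$ from the list of values $M_i(q)$. Call the remaining values $Z_1\le\dots\le Z_n$ and their sum $A$. Then $q=A+Z_k$, and the shape $\bz_q=(Z_1,\dots,Z_n)/A$ satisfies $\Sigma_k(q)/q=f_k(\bz_q)$.

Let $j<k$, and let $q'$ be the largest number not exceeding $q$ with $r(q'-)\le j$. The functions $M_1,\dots,M_j$ are constant on $[q',q]$, so $h(q'-)\le Z_j$. By \eqref{speed}, $q-q'\ge Z_k-Z_j$, that is, $q'\le A+Z_j$. Hence
$$\frac{\Sigma_j(q')}{q'}\ \ge\ \frac{Z_1+\dots+Z_j}{A+Z_j}\ =\ f_j(\bz_q).$$
Note that $q'\ge\Sigma_j(q')=\Sigma_j(q)$, which tends to infinity with $q$.

Let $j>k$, and let $q''$ be the least number not below $q$ with $r(q''+)>j$. The functions $M_{j+1},\dots,M_{n+1}$ are constant on $[q,q'']$, with values $Z_j,\dots,Z_n$. So $h(q''+)\ge Z_j$, and \eqref{speed} gives $q''\ge A+Z_j$. Hence
$$\frac{\Sigma_j(q'')}{q''}\ =\ 1-\frac{Z_j+\dots+Z_n}{q''}\ \ge\ 1-\frac{Z_j+\dots+Z_n}{A+Z_j}\ =\ f_j(\bz_q).$$

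Finally, let $q\to\infty$ along a sequence of such points for which $\Sigma_k(q)/q\to\varphi_k(\bt)$ and $\bz_q$ converges. The limit is the required shape.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{T1}]
Plainly (iii) implies (i). Proposition \ref{decomp}, applied for each $k$, shows that (i) implies (ii).

Take $\delta$ and $s$ from Theorem \ref{T2}. By \eqref{fmax} and compactness there is a $\gamma>0$ such that a shape lies in $\Delta(\delta)$ as soon as
\begin{equation}\label{near}
f_k(\bz)\ge\frac k{n+1}-\gamma
\end{equation}
for one value of $k$. A shape whose smallest coordinate is close to $1/n$ is close to $(\frac1n,\dots,\frac1n)$. So we can choose $c>0$ such that $z_1\ge1/(n+c)$ implies \eqref{near} for all $k$.

Assume (ii). A shape attaining the maximum for $k=1$ has $z_1=1/\omega_{n-1}\ge1/(n+c)$. Hence the $k$-th maximum is at least $k/(n+1)-\gamma$ for every $k$, and it is attained in $\Delta(\delta)$. Apply Theorem \ref{T2} to $\cZ\cap\Delta(\delta)$ and remove the countably many algebraic numbers from $\bK$. In view of \eqref{dict}, this gives (iii).
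\end{proof}

\section{Proof of Theorem \ref{T2}: the local step}

\subsection{Preliminaries}\label{prelim}
Let $\cP_\R$ and $\cP_\Z$ be the sets of real and of integer polynomials of degree at most $n$, with the Euclidean norm $\|\cdot\|$ on coefficients. On the Veronese curve the norm \eqref{norm} becomes
$$N_q(F):=\max\{\|F\|,\ e^q|F(\xi)|\}.$$
Polynomials are evaluated only in $[-1,1]$, where $F$ and its derivatives are $O(\|F\|)$ and \eqref{sum} holds uniformly.

Let $C$ be a large constant depending only on $n$, and put
$$b:=\frac1{2C},\qquad \ve:=\frac{b^2}{n^2}.$$
Let $H_0$ be sufficiently large in terms of $n$ and $C$.

\begin{defn}
A \emph{seed} of height $H\ge H_0$ is a pair $(P,\alpha)\in\cP_\Z\times\R$ such that
\begin{enumerate}
\item[(S1)] $P$ is primitive, $\|P\|=H$, and $P$ is irreducible of degree $n$ modulo $2$;
\item[(S2)] $P(\alpha)=0$ and $\beta:=|P'(\alpha)|/H\le H^{-b}$;
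\item[(S3)] the \emph{interval of the seed}, $[\alpha-H^{-C},\alpha+H^{-C}]$, lies in $[-1,1]$.
\end{enumerate}
\end{defn}

Seeds exist. Indeed, take $P_0\in\cP_\Z$ irreducible of degree $n$ modulo $2$ with $P_0(0)=-1$, and let $P=P_0+2mx^2$ with $m$ a large integer. Then $\|P\|\asymp m$, and $P$ has a root $\alpha\in(0,m^{-1/2})$, at which $|P'(\alpha)|\ll m^{1/2}$.

The following proposition supplies one level of the Cantor set.

\begin{proposition}\label{step}
If $C$ is large enough, there is a $\delta>0$ depending only on $n$ and $C$ with the following property. Given a seed $(P,\alpha)$ of height $H$ and a shape $\bz\in\Delta(\delta)$, there are $\lceil H\rceil$ seeds, called its children, such that:
\begin{enumerate}
\item[(i)] their heights lie between $H^2$ and $H^{2C}$, and their intervals are contained in that of $(P,\alpha)$ and are at least $H^{-2C(n+1)}$ apart.
\end{enumerate}
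Moreover, if $\xi$ lies in the interval of a child of height $\widetilde H$ and $1\le k\le n$, then
\begin{enumerate}
\item[(ii)] $S_k(\xi,q)\le f_k(\bz)\,q+O(1)$ whenever $H^{n+1+b}\le e^q\le\widetilde H^{n+1+b}$;
\item[(iii)] $S_k(\xi,q)=f_k(\bz)\,q+O(1)$ for some $q\ge\log H$.
\end{enumerate}
\end{proposition}

The proof takes up the rest of this section. Define $\kappa>0$ by
\begin{equation}\label{kappa}
\frac1{n+1}-\kappa=\max\Big\{\frac1{n+1+b},\ \frac{1-\ve}{n+1-\ve}\Big\},
\end{equation}
and choose $\delta>0$ so small that
\begin{equation}\label{delta}
\delta\le\frac1{2nC}\qquad\text{and}\qquad f_k(\bz)\ge\frac k{n+1}-\frac\kappa n\quad(\bz\in\Delta(\delta),\ 1\le k\le n).
\end{equation}

Fix the seed and the shape. We write $A\lesssim B$, or $A=O^*(B)$, if $|A|\le H^KB$ for an exponent $K$ which depends on $n$ \emph{but not on $C$}. A parameter $X\ge H^C$ will be introduced shortly. Only finitely many exponents $K$ occur, and $C$ is fixed so large that each $H^K$ is negligible beside $X^{1/(8n)}$.

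We need Liouville's inequality in the form
\begin{equation}\label{liou}
|G(\alpha)|\gg H^{-n}\,(\|G\|+H)^{1-n}\qquad\text{for }G\in(\cP_\Z+\R P)\setminus\R P .
\end{equation}
To see this, choose $F\in\cP_\Z$ with $F-G\in\R P$ and $\|F\|\le\|G\|+H$. Let $a$ be the leading coefficient of $P$ and $\alpha=\alpha_1,\dots,\alpha_n$ its roots. As $P$ is irreducible and does not divide $F$, the number $a^n\prod_iF(\alpha_i)$ is a non-zero integer. Also $|F(\alpha_i)|\ll\|F\|\max\{1,|\alpha_i|\}^n$ and $|a|\prod_i\max\{1,|\alpha_i|\}\le H$. So $1\ll|F(\alpha)|\,\|F\|^{n-1}H^n$, which gives \eqref{liou}. The case $G=P'$ yields
\begin{equation}\label{beta}
\beta\gg H^{-2n}.
\end{equation}

\subsection{The lattice $\Gamma$ and its short vector}
For real $t$ define the linear form
$$\ell_t(F):=F'(\alpha)+tF(\alpha).$$
To first order, $\ell_t(F)/t$ is the value of $F$ at $\alpha+1/t$. Note that $\ell_t(P)=P'(\alpha)\ne0$.

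For $|\tau|\ge1$, let $E$ be the kernel of $\ell_\tau$ in $\cP_\R$, and let
$$\pi(F):=F-\frac{\ell_\tau(F)}{P'(\alpha)}\,P$$
be the projection onto $E$ along $P$. Since $P$ is primitive, $\Gamma:=\pi(\cP_\Z)$ is a lattice in $E$ isomorphic to $\cP_\Z/\Z P$. Its covolume is the reciprocal of the distance from $P$ to $E$. The form $\ell_\tau$ has norm $\asymp|\tau|$, so
\begin{equation}\label{covol}
\operatorname{covol}\Gamma\asymp X^n,\qquad\text{where}\quad X:=\Big(\frac{|\tau|}{\beta H}\Big)^{1/n}.
\end{equation}

Minkowski's theorem gives a non-zero vector of $\Gamma$ of length $O(X)$. Condition (S2) allows us to save a power of $X$.

\begin{lemma}\label{exit}
We can choose $\tau$ so that $H^C\le X\le H^{C+5}$ and $\Gamma$ has a non-zero vector of length $O(X^{1-\ve})$.
\end{lemma}

\begin{proof}
Put $\tau_0=H^{nC+1}$. Give the orthogonal complement $P^\perp$ of $P$ the norm
$$|U|_*:=\max\{\|U\|,\ \tau_0|U(\alpha)|\}.$$
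Evaluation at $\alpha$ vanishes on $P$, so it has norm $\asymp1$ on $P^\perp$. Thus the unit ball has volume $\asymp1/\tau_0$. The orthogonal projection of $\cP_\Z$ to $P^\perp$ is a lattice of covolume $1/H$. Let $U_1,\dots,U_n$ be a reduced basis of it, and write $|U_i|_*=\mu_iH^C$. Then $\mu_1\cdots\mu_n\asymp1$. By \eqref{liou}, $U_i(\alpha)\ne0$. For any $\tau$, the vector $\pi(U_i)$ is a non-zero element of $\Gamma$, and
\begin{equation}\label{piU}
\|\pi(U_i)\|\le\|U_i\|+|\ell_\tau(U_i)|/\beta .
\end{equation}

\smallskip
\noindent\emph{Case (i): $\mu_1\le\beta^{1/n^2}$.} Put $U=U_1$. If $|U'(\alpha)|\ge\beta\tau_0|U(\alpha)|$, take $\tau=-U'(\alpha)/U(\alpha)$. Otherwise take $\tau=\beta\tau_0$. Either way $|\tau|\ge\beta\tau_0$, so that $X\ge H^C$, and $|\ell_\tau(U)|\le2\beta|U|_*$. By \eqref{piU},
$$\|\pi(U)\|\le3\mu_1H^C\le3\beta^{1/n^2}X .$$

\smallskip
\noindent\emph{Case (ii): $\mu_1>\beta^{1/n^2}$.} Now $\mu_i\ll\beta^{-(n-1)/n^2}$ for all $i$. Let $V$ be the orthogonal projection of the polynomial $x-\alpha$ to $P^\perp$. It differs from $x-\alpha$ by $O(1/H)$ times $P$. Hence $V(\alpha)=0$, $|V|_*\ll1$ and $V'(\alpha)=1+O(\beta)$. On expanding $V$ in the reduced basis and using \eqref{red}, we find a basis vector $U$ with
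$$|U'(\alpha)|\gg|U|_*\ge\tau_0|U(\alpha)| .$$
Take $\tau=-U'(\alpha)/U(\alpha)$. Then $|\tau|\gg\tau_0$, so $X\gg\beta^{-1/n}H^C$. In particular $X\ge H^C$. Since $\ell_\tau(U)=0$,
$$\|\pi(U)\|=\|U\|\ll\beta^{-(n-1)/n^2}H^C\ll\beta^{1/n^2}X .$$

\smallskip
It remains to bound $X$ from above. If $\tau=\beta\tau_0$ then $X=H^C$. Otherwise $\tau=-U'(\alpha)/U(\alpha)$, where $\|U\|\ll H^{C+2}$ by \eqref{beta}. Then \eqref{liou} gives $|\tau|\ll H^{n(C+3)}$, and \eqref{beta} gives $X^n\ll H^{n(C+5)-1}$. So $X\le H^{C+5}\le H^{1/b}$. Finally, (S2) gives $\beta^{1/n^2}\le H^{-b/n^2}\le X^{-\ve}$.
\end{proof}

Fix this $\tau$, and let $G_1,\dots,G_n$ be a reduced basis of $\Gamma$. Every $G\in E$ satisfies
\begin{equation}\label{val}
|G(\alpha)|=|G'(\alpha)|/|\tau|\ll\|G\|/|\tau| .
\end{equation}
For non-zero $G\in\Gamma$ we combine this with \eqref{liou} and \eqref{beta} to get
$$(\|G\|+H)^n\gg|\tau|H^{-n}\gg X^nH^{-3n}.$$
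Together with \eqref{covol} and Lemma \ref{exit}, this shows that
\begin{equation}\label{Gi}
XH^{-3}\ll\|G_i\|\ll XH^{3n-3}\quad(1\le i\le n),\qquad \|G_1\|\ll X^{1-\ve}.
\end{equation}
By \eqref{red}, a vector of $E$ of length $O^*(X)$ has coordinates $O^*(1)$ in this basis.

\subsection{A sublattice of shape $\bz$}
Put
$$\Pi:=(XH^{3n})^n,\qquad Z_j:=\Pi^{z_j}\quad(1\le j\le n).$$
Then $Z_1\cdots Z_n=\Pi$. Since $\Pi\le H^{2nC}$, the first part of \eqref{delta} gives
\begin{equation}\label{Zj}
XH^{3n-1}\le Z_1\le\dots\le Z_n\le XH^{3n+1}.
\end{equation}

Take an orthonormal basis $u_1,\dots,u_n$ of $E$. Consider the $n\times n$ matrix whose $j$-th column lists the coordinates of $Z_ju_j$ in the basis $G_1,\dots,G_n$. Its entries are $O^*(1)$. Round its first row to integers and apply Lemma \ref{prim} to the other rows, changing no entry by more than $H$. The new columns define vectors $W_1,\dots,W_n\in\Gamma$. By \eqref{Gi} and \eqref{Zj},
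\begin{equation}\label{Wj}
W_j=Z_j\big(u_j+O(1/H)\big).
\end{equation}
The lattice $W$ spanned by these vectors maps onto $\Gamma/\Z G_1$. So $\Gamma/W$ is cyclic and generated by $G_1$. Its order $N$ satisfies
\begin{equation}\label{N}
N\asymp\Pi/X^n=H^{3n^2}.
\end{equation}

Let $\chi:\Gamma\to\Q/\Z$ be the homomorphism with kernel $W$ and $\chi(G_1)=1/N$. Choose $\zeta_i\in[0,\frac12)$ with $2\zeta_i\equiv\chi(G_i)$ modulo $1$, and define $\zeta:\Gamma\to\Q$ by $\zeta(\sum a_iG_i):=\sum a_i\zeta_i$. Then
\begin{equation}\label{zeta}
\zeta_1=\frac1{2N},\qquad\zeta(2W)\subset\Z,\qquad\zeta(NG_1+2W)\subset\tfrac12+\Z .
\end{equation}

We need one more vector, which will give rise to the new seed. The polynomial $x-\alpha-1/\tau$ lies in $E$, has derivative $1$ and has norm $O(1)$. The unit sphere of $E$ is connected, as $n\ge2$, so it contains a polynomial $u$ with $u'(\alpha)=1/H$. By \eqref{Wj}, the coset $NG_1+2W$ has a point $G_*$ within $O(Z_n)$ of $H^2Z_nu$. Thus
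\begin{equation}\label{Gstar}
\|G_*\|\asymp H^2Z_n,\qquad|G_*'(\alpha)|\asymp HZ_n,\qquad\zeta(2G_*)\text{ is an odd integer}.
\end{equation}

\subsection{Realising $\zeta$ at points of the curve}
Put
$$\eta:=X^{-1/(4n)},\qquad T:=|\tau|X^{-3/4},\qquad v_i:=G_i(\alpha)/P'(\alpha).$$
We check the hypothesis of Lemma \ref{kron}. Let $\ba\in\Z^n$ be non-zero with $\eta\sum|a_i|<c_0$. Then $G=\sum a_iG_i$ has norm $O^*(X/\eta)$. By \eqref{liou}, for some $K=K(n)$,
$$T\,|\ba\cdot\bv|=X^{n-3/4}\,|G(\alpha)|\ \ge\ H^{-K}X^{1/4}\eta^{n-1}=H^{-K}\eta^{-1}\ \ge\ c_0 ,$$
as required.

If $F\in\cP_\Z$ and $\pi(F)=G_i$, then $\ell_t(F)/P'(\alpha)$ is an affine function of $t$ with slope $v_i$. Adding $P$ to $F$ increases this function by $1$. So, by Lemma \ref{kron}, every closed interval of length $2T$ contains a $t$ for which there are $F_1,\dots,F_n\in\cP_\Z$ with
\begin{equation}\label{Fi}
\pi(F_i)=G_i,\qquad\Big|\frac{\ell_t(F_i)}{P'(\alpha)}-\zeta_i\Big|\le\eta\qquad(1\le i\le n).
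\end{equation}
Choose one such $t$ within $T$ of each of the points $\tau+3mT$, for $0\le m<\lceil H\rceil$. These values of $t$ are at least $T$ apart, and each satisfies $|t-\tau|\lesssim|\tau|X^{-3/4}$. Each will give one child.

Fix one such $t$ and the corresponding $F_i$. Then $P,F_1,\dots,F_n$ is a basis of $\cP_\Z$. We have
$$F_i-G_i=\Big(\frac{\ell_t(F_i)}{P'(\alpha)}+(\tau-t)v_i\Big)P,$$
and $v_i\lesssim X/|\tau|$ by \eqref{val} and \eqref{beta}. Therefore
\begin{equation}\label{close}
\|F_i-G_i\|\lesssim X^{1/4}.
\end{equation}

Now put
$$x_t:=\alpha+\frac1t,\qquad\sigma:=\frac{P'(\alpha)}t,\qquad\rho:=\eta^{1/2}X^{-n-1},\qquad J_t:=[x_t-\rho,\,x_t+\rho].$$
Then $|\sigma|\asymp X^{-n}$. All points of $J_t$ are within $2/|\tau|=O^*(X^{-n})$ of $\alpha$. Since $n\ge2$ and $X\ge H^C$, the interval $J_t$ lies in the interval of $(P,\alpha)$. For $\|F\|\lesssim X$, Taylor's formula gives
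$$F(x_t)=\frac{\ell_t(F)}t+O^*(X^{1-2n})=\sigma\Big(\frac{\ell_t(F)}{P'(\alpha)}+O^*(X^{-1})\Big),$$
and $F$ varies by $O^*(\eta^{1/2}X^{-n})$ on $J_t$. By \eqref{Fi}, it follows that
\begin{equation}\label{values}
P(x)=\sigma\big(1+O^*(\eta^{1/2})\big),\qquad F_i(x)=\sigma\big(\zeta_i+O^*(\eta^{1/2})\big)\qquad(x\in J_t).
\end{equation}
At $x=x_t$ the same holds with $\eta$ in place of $\eta^{1/2}$.

Let $G=\sum a_iG_i\in\Gamma$ have $\zeta(G)\in\Z$ and $\|G\|\lesssim X$. Its \emph{lift} is the integer polynomial
$$G^\sharp:=\sum a_iF_i-\zeta(G)\,P .$$
The $a_i$ and $\zeta(G)$ are $O^*(1)$. So \eqref{close} and \eqref{values} give
\begin{equation}\label{lift}
\|G^\sharp-G\|\lesssim X^{1/4},\qquad G^\sharp(x_t)\lesssim\eta X^{-n},\qquad G^\sharp(x)\lesssim\eta^{1/2}X^{-n}\quad(x\in J_t).
\end{equation}

\subsection{The children: proof of part (i)}
Let $R$ be the lift of $2G_*$. By \eqref{Gstar}, $R\equiv P$ modulo $2$. By \eqref{Gstar} and \eqref{lift},
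$$\|R\|\asymp H^2Z_n,\qquad|R'(x)|\asymp HZ_n\quad(x\in J_t).$$
Since $R(x_t)\lesssim\eta X^{-n}$ and $Z_n\ge X$, the polynomial $R$ has a root $\widetilde\alpha$ with $|\widetilde\alpha-x_t|\lesssim\eta X^{-n-1}$. In particular $|\widetilde\alpha-x_t|\le\rho/2$.

Let $\widetilde P$ be $R$ divided by its content, and put $\widetilde H=\|\widetilde P\|$. The content is odd, so $\widetilde P\equiv P$ modulo $2$ and (S1) holds. The content also divides the coordinates of $R$ in the basis $P,F_1,\dots,F_n$, so it is $O^*(1)$. Hence
\begin{equation}\label{Ht}
X\lesssim\widetilde H\lesssim X,\qquad\text{and so}\qquad H^2\le X^{1/2}\le\widetilde H\le H^{3C/2}.
\end{equation}
Next,
$$\frac{|\widetilde P'(\widetilde\alpha)|}{\widetilde H}=\frac{|R'(\widetilde\alpha)|}{\|R\|}\ll\frac1H\le\widetilde H^{-2/(3C)} .$$
As $2/(3C)>b$, this gives (S2). Also $\widetilde H^{-C}\le X^{-C/2}\le\rho/2$. So the interval of $(\widetilde P,\widetilde\alpha)$ lies in $J_t$, and hence in the interval of $(P,\alpha)$. Thus $(\widetilde P,\widetilde\alpha)$ is a seed.

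For two of the chosen values $t\ne t'$ we have
$$|x_t-x_{t'}|\gg T/\tau^2\ge H^{-1}X^{-n-3/4}.$$
So $J_t$ and $J_{t'}$ are at least $X^{-n-1}\ge H^{-2C(n+1)}$ apart. This proves part (i).

\subsection{The successive minima: proof of parts (ii) and (iii)}
Let $\xi\in J_t$ and put $Y:=X^{1-\ve}$. By \eqref{Gi}, \eqref{N}, \eqref{zeta}, \eqref{close} and \eqref{values},
\begin{equation}\label{PF}
|P(\xi)|\asymp X^{-n},\qquad\|F_1\|\ll Y,\qquad|F_1(\xi)|\asymp\frac{X^{-n}}N\asymp\frac1\Pi .
\end{equation}
We consider three ranges of $q$, which together cover the range in part (ii).

\smallskip
\noindent\emph{Range (a): $H^{n+1+b}\le e^q\le X^nY$.} Here
$$\log H\le\frac q{n+1+b}\qquad\text{and}\qquad q-n\log X\le\frac{1-\ve}{n+1-\ve}\,q .$$
Since $N_q(P)\asymp\max\{H,e^qX^{-n}\}$, definition \eqref{kappa} gives
\begin{equation}\label{deep}
L_1(\xi,q)\le\Big(\frac1{n+1}-\kappa\Big)q+O(1).
\end{equation}

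\smallskip
\noindent\emph{Range (b): $X^nY\le e^q\le\Pi Y$.} Here $N_q(F_1)\ll Y$ by \eqref{PF}, and $\log Y\le\frac{1-\ve}{n+1-\ve}\,q$. So \eqref{deep} holds again.

\smallskip
The numbers $L_2,\dots,L_k$ are the $k-1$ smallest of $L_2,\dots,L_{n+1}$. In both ranges, \eqref{sum} and \eqref{deep} therefore give
$$S_k(\xi,q)\le L_1+\frac{k-1}n\,(q-L_1)+O(1)\le\Big(\frac k{n+1}-\frac\kappa n\Big)q+O(1).$$
By \eqref{delta}, this is at most $f_k(\bz)q+O(1)$.

\smallskip
\noindent\emph{Range (c): $\Pi Y\le e^q\le\max\{\widetilde H^{n+1+b},\,\Pi Z_n\}$.} By \eqref{Ht} we have $\widetilde H^b\le H$, so $e^q\lesssim X^{n+1}$ in this range. Let $V_j$ be the lift of $2W_j$. By \eqref{lift}, $\|V_j\|\asymp Z_j$ and $e^q|V_j(\xi)|\lesssim\eta^{1/2}X$. Together with \eqref{PF}, this gives
$$N_q(V_j)\asymp Z_j\quad(1\le j\le n),\qquad N_q(F_1)\asymp e^q/\Pi .$$

These $n+1$ integer polynomials are linearly independent. Indeed, the $\pi(V_j)=2W_j$ are independent, and the linear form sending $P$ to $1$ and each $F_i$ to $\zeta_i$ vanishes on every $V_j$ but not on $F_1$. Their norms, in increasing order, are thus upper bounds for the successive minima. The product of these norms is $\asymp e^q$, so by \eqref{sum} each upper bound is sharp up to a constant. In other words, up to $O(1)$ the $L_i(\xi,q)$ are the numbers
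$$z_1\log\Pi,\ \dots,\ z_n\log\Pi,\qquad q-\log\Pi$$
in increasing order. Consequently
$$S_k(\xi,q)=\min\big\{(z_1+\dots+z_k)\log\Pi,\ \ q-(z_k+\dots+z_n)\log\Pi\big\}+O(1).$$

After division by $q$, the first term in the minimum decreases and the second increases. They agree at $q=(1+z_k)\log\Pi$, where both equal $f_k(\bz)q$. So $S_k(\xi,q)\le f_k(\bz)q+O(1)$ throughout range (c), which completes part (ii). Equality holds, up to $O(1)$, when $e^q=\Pi Z_k$. This point lies in range (c), since $Y\le Z_k\le Z_n$. That proves part (iii), and with it Proposition \ref{step}. \qed

\section{Proof of Theorem \ref{T2}: the Cantor set}

\subsection{The set $\bK$ and its exponents}
Fix $C$ and $\delta$ as in Proposition \ref{step}. Let $\bz^{(1)},\bz^{(2)},\dots$ run through $\cZ$ periodically. Level $1$ consists of a single seed. Level $m+1$ consists of the children of the seeds of level $m$, formed with the shape $\bz^{(m)}$. Let $\bK(m)$ be the union of the intervals of the seeds of level $m$, and put
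$$\bK:=\bigcap_{m=1}^\infty\bK(m).$$

A point $\xi\in\bK$ lies in the intervals of a chain of seeds with heights $H_1<H_2<\cdots$ tending to infinity. The ranges $H_m^{n+1+b}\le e^q\le H_{m+1}^{n+1+b}$ cover all large $q$. So part (ii) of Proposition \ref{step} gives $\varphi_k(\xi)\le\max_{\bz\in\cZ}f_k(\bz)$. Each shape in $\cZ$ is used infinitely often, so part (iii) gives the reverse inequality.

\subsection{A measure on $\bK$ and completion of the proof}
Give the first seed mass $1$, and share the mass of each seed equally among its children. This defines a probability measure $\mu$ on $\bK$ without atoms. A seed of height $H$ beyond the first level has a parent of height at least $H^{1/(2C)}=H^b$. Its mass is therefore at most $H^{-b}$.

Let $J$ be a short interval containing at least two points of $\bK$. Consider the seed of highest level whose interval contains $J\cap\bK$, and let $H$ be its height. Then $J$ meets the intervals of two children of this seed, so $|J|\ge H^{-2C(n+1)}$. If $J$ is short enough, the seed is not the first one. Hence
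$$\mu(J)\le H^{-b}\le|J|^s,\qquad\text{where}\quad s:=\frac{b^2}{n+1}.$$
The mass distribution principle (see for example \cite[\S7]{BDV}) states that a set carrying a probability measure with $\mu(J)\ll|J|^s$ for all short intervals $J$ has Hausdorff dimension at least $s$. So $\dim\bK\ge s$, and Theorem \ref{T2} is proved. \qed

\begin{thebibliography}{99}

\bibitem{BDV} V. Beresnevich, D. Dickinson and S. Velani, \emph{Measure theoretic laws for lim sup sets}, Mem. Amer. Math. Soc. \textbf{179} (2006), no. 846.

\bibitem{Bug03} Y. Bugeaud, \emph{Mahler's classification of numbers compared with Koksma's}, Acta Arith. \textbf{110} (2003), 89--105.

\bibitem{Bug16} Y. Bugeaud, \emph{Exponents of Diophantine approximation}, in: Dynamics and Analytic Number Theory, London Math. Soc. Lecture Note Ser. \textbf{437}, Cambridge Univ. Press, 2016. Numbering as in arXiv:1502.03052.

\bibitem{BCC} Y. Bugeaud, Y. Cheung and N. Chevallier, \emph{Hausdorff dimension and uniform exponents in dimension two}, arXiv:1610.06374.

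\bibitem{BL} Y. Bugeaud and M. Laurent, \emph{Exponents of Diophantine approximation and Sturmian continued fractions}, Ann. Inst. Fourier \textbf{55} (2005), 773--804.

\bibitem{Cas} J. W. S. Cassels, \emph{An Introduction to the Geometry of Numbers}, Springer, 1959.

\bibitem{DS} H. Davenport and W. M. Schmidt, \emph{Approximation to real numbers by algebraic integers}, Acta Arith. \textbf{15} (1969), 393--416.

\bibitem{EW} S. Elizalde and K. Woods, \emph{The probability of choosing primitive sets}, J. Number Theory \textbf{125} (2007), 39--49.

\bibitem{Ger} O. N. German, \emph{On Diophantine exponents and Khintchine's transference principle}, Mosc. J. Comb. Number Theory \textbf{2} (2012), 22--51.

\bibitem{Jar} V. Jarn\'{\i}k, \emph{Zum Khintchineschen ``\"Ubertragungssatz''}, Trav. Inst. Math. Tbilissi \textbf{3} (1938), 193--212.

\bibitem{KMW} D. Kleinbock, N. Moshchevitin and B. Weiss, \emph{Singular vectors on manifolds and fractals}, arXiv:1912.13070.

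\bibitem{Lau} M. Laurent, \emph{On transfer inequalities in Diophantine approximation}, in: Analytic Number Theory, Cambridge Univ. Press, 2009, 306--314.

\bibitem{Mar} A. Marnat, \emph{About Jarn\'{\i}k's-type relation in higher dimension}, Ann. Inst. Fourier \textbf{68} (2018), 131--150.

\bibitem{Poe} A. Po\"els, \emph{On uniform polynomial approximation}, arXiv:2405.07219.

\bibitem{PR} A. Po\"els and D. Roy, \emph{Simultaneous rational approximation to successive powers of a real number}, arXiv:2109.14141.

\bibitem{Roy04} D. Roy, \emph{Approximation to real numbers by cubic algebraic integers I}, Proc. London Math. Soc. \textbf{88} (2004), 42--62.

\bibitem{Roy07} D. Roy, \emph{On two exponents of approximation related to a real number and its square}, Canad. J. Math. \textbf{59} (2007), 211--224.

\bibitem{Roy15} D. Roy, \emph{On Schmidt and Summerer parametric geometry of numbers}, Ann. of Math. \textbf{182} (2015), 739--786.

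\bibitem{Roy16} D. Roy, \emph{Spectrum of the exponents of best rational approximation}, Math. Z. \textbf{283} (2016), 143--155.

\bibitem{Sch} W. M. Schmidt, \emph{On heights of algebraic subspaces and Diophantine approximations}, Ann. of Math. \textbf{85} (1967), 430--472.

\bibitem{SS09} W. M. Schmidt and L. Summerer, \emph{Parametric geometry of numbers and applications}, Acta Arith. \textbf{140} (2009), 67--91.

\bibitem{SS16} W. M. Schmidt and L. Summerer, \emph{The generalization of Jarn\'{\i}k's identity}, Acta Arith. \textbf{175} (2016), 119--136.

\end{thebibliography}

\end{document}
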